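# The geometric Whittaker model and vanishing sheaves with modular coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bezrukavnikov and Deshpande described the bi-Whittaker category of a reductive group, and its vanishing sheaves, in terms of central $\overline{\mathbb Q}_\ell$-sheaves on a maximal torus. We treat coefficients in $\overline{\mathbb F}_\ell$ for every $\ell\ne p$. Their description of the bi-Whittaker category survives exactly when $\ell\nmid|W|$, and its abelian form survives for all $\ell\ge5$. We give a replacement valid for every $\ell$, and identify vanishing perverse sheaves with bi-Whittaker perverse sheaves for every $\ell$. We also prove the Braverman–Kazhdan exactness conjecture for $\ell$-adic $\gamma$-sheaves.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p>0$. Let $\ell\neq p$, and let $\Lambda$ be $\overline{\mathbb F}_\ell$ or $\overline{\mathbb Q}_\ell$. Write $D(-)$ for the bounded constructible derived category of $\Lambda$-sheaves and $*$ for convolution with compact supports.

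Fix opposite Borel subgroups $TU$ and $B^-=TV$, and a pinning $f_\alpha:SL_2\to G$. Let $W$ be the Weyl group, $d=\dim U$ and $r=\dim T$. Let $\mathcal L$ be the pullback to $U$ of a nontrivial Artin–Schreier sheaf $\mathrm{AS}$ under the sum of the simple root coordinates. Put
$$e_\psi=\mathcal L[2d],\qquad e=\Lambda_V[2d],\qquad m=e*e_\psi .$$

The *bi-Whittaker category* is $\mathcal W=e_\psi*D(G)*e_\psi$. Its heart $\mathcal A$ consists of the $A$ with $A[-d]$ perverse. The formula $m*A=\xi(A)*m$ defines a monoidal functor $\xi:\mathcal W\to D(T)$ (see §4).

A conjugation-equivariant complex $Z\in D_G(G)$ is *vanishing* if $e*Z$ is supported on $B^-$. Then $e*Z=\operatorname{res}(Z)*e$ with $\operatorname{res}(Z)\in D(T)$. Vanishing complexes form a monoidal subcategory $D_G^\circ(G)$. On it, the monoidal functor $\operatorname{Wh}(Z)=Z*e_\psi\in\mathcal W$ satisfies $\xi\operatorname{Wh}=\operatorname{res}$.

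### Known results

For $\Lambda=\overline{\mathbb Q}_\ell$, Bezrukavnikov and Deshpande [BD, Theorems 1.3 and 1.4] identify $\mathcal W$ with the central objects of $D_W(T)$, and $D^\circ_G(G)$ with the central objects of $D_{N(T)}(T)$. In particular the two hearts agree. They use the vanishing theorem of [Ch] and [BITV]. Another construction of the resulting symmetric structure on $\mathcal W$ is in [RD].

For $D$-modules, see [Gi], [Lo], [BG], [Ga] and [GG]. Gannon and Ginzburg [GG] prove the $D$-module version of the exactness conjecture [BK, Conjecture 1.8] and leave the $\ell$-adic version open.

The modular results I know of concern monodromic sheaves, as in [BR], or assume $\ell\nmid|W|$, as in [BITV]. The proofs in [BD] and [BITV] use that the unit object is a direct summand of the Springer sheaf, which can fail modulo $\ell$.

### New results

A *Kummer sheaf* is a tame rank-one local system $\chi$ on $T$. Call a perverse sheaf $M$ on $T$ **flat** if $H^i_c(T,M\otimes\chi)=0$ for all $i\ne0$ and all Kummer sheaves $\chi$.

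For a root $\alpha$, let $\nu_\alpha:T\to[T/\mathbb G_m]$ be the stack quotient by translation through $\alpha^\vee$. The formula $s_\alpha(t)=\alpha^\vee(\alpha(t)^{-1})t$ gives an isomorphism $\nu_\alpha s_\alpha\cong\nu_\alpha$. Call a $W$-equivariant object $M$ of $D(T)$ **central** if $s_\alpha$ acts as the identity on $\nu_{\alpha!}M$ for every simple $\alpha$. When $2\ne0$ in $\Lambda$, this is the notion of [BD] (Lemma 7.1).

Let $\mathcal E$ be the category of flat central $W$-equivariant perverse sheaves on $T$. Let $D^b(\mathcal E)$ be the category of bounded complexes in $\mathcal E$, modulo those that are acyclic as complexes of perverse sheaves.

**Theorem A.** For all $G$, $p$ and $\Lambda$, the category $\mathcal E$ is closed under convolution, and there is an equivalence of monoidal stable $\infty$-categories
$$\mathcal W\simeq D^b(\mathcal E).$$
In particular, convolution on $\mathcal W$ extends to a symmetric monoidal ($E_\infty$) structure.

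**Theorem B.**

1. If $|W|\ne0$ in $\Lambda$, then $\xi$ lifts to a t-exact monoidal equivalence from $\mathcal W$ onto the central objects of $D_W(T)$. If $|W|=0$ in $\Lambda$, there is no fully faithful triangulated monoidal functor $\mathcal W\to D_W(T)$.
2. Suppose that the parabolic subgroups of $W$ of rank at most $2$ have order invertible in $\Lambda$. This holds for every $G$ if $\ell\geq5$. Then $\xi$ lifts to an equivalence from $\mathcal A$ onto the central $W$-equivariant perverse sheaves. This conclusion fails for $G=SL_2$ and $\Lambda=\overline{\mathbb F}_2$.

**Theorem C.** For all $G$, $p$ and $\Lambda$, the category $D^\circ_G(G)$ is stable under perverse truncation, and $\operatorname{Wh}$ is an equivalence from its heart onto $\mathcal A$. Moreover, $\operatorname{Wh}$ has a t-exact monoidal section $\mathcal W\to D^\circ_G(G)$.

**Theorem D.** Let $Z$ be a vanishing perverse sheaf. Then $Z*-$ is t-exact on $D(G)$ if and only if $\operatorname{res}(Z)$ is flat. In particular, convolution with an $\ell$-adic $\gamma$-sheaf of Braverman and Kazhdan is t-exact.

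For $\overline{\mathbb Q}_\ell$, Theorem B(1) recovers the equivalence of [BD, Theorem 1.4]. Apart from the application to $\gamma$-sheaves, the proofs use neither the theorems of [BD] nor the earlier vanishing theorems. I do not treat integral coefficients, and I extend [BD, Theorem 1.3] only to the extent stated in Theorem C.

The use of the bimodule $D(T)$ and of the Kazhdan–Laumon sheaves [KL] comes from [BD]. Other borrowed ideas are credited where they occur.

## 2. Conventions

All t-structures are perverse, Tate twists are omitted, and sheaves on locally closed subsets are extended by zero. The unit skyscraper sheaf is $\delta$, and $wM$ means $w_*M$. We use the following standard facts; for the first two see [BBD, §§4.1–4.2].

**(P1)** For an affine map $f$, the functor $f_!$ is left t-exact and $f_*$ is right t-exact. Hence $D^{\ge0}*D^{\ge0}\subset D^{\ge0}$ for actions of affine groups.

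**(P2)** Shifted pullback along a smooth surjection with connected fibres is fully faithful on perverse sheaves, and its image is closed under subquotients. Perverse sheaves equivariant under a connected group form a full subcategory closed under subquotients.

**(P3)** For a connected unipotent group with a multiplicative local system, the equivariant complexes form a thick full subcategory. Convolution with the associated idempotent is left adjoint to its inclusion. Such a complex has zero stalk at any point whose stabilizer contains a connected subgroup on which the local system is nontrivial.

A complex on a $T$-variety is **negligible** if each of its perverse composition factors is equivariant under some coroot. For perverse $M$, let $\lambda(M)$ be the number of composition factors that are not negligible.

## 3. Flat sheaves on a torus

The arguments for Lemma 3.1 and Proposition 3.2(a) are modelled on the Mellin transform of [GL]. Throughout, $S$ is any variety.

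**Lemma 3.1.** If $K\in D(T\times S)$ and $\operatorname{pr}_{S!}(K\otimes\chi)=0$ for all Kummer sheaves $\chi$, then $K=0$.

*Proof.* By base change and induction on $r$, assume $T=\mathbb G_m$ and $S$ is a point. Perverse sheaves then have $H^i_c$ only for $i=0,1$. So the perverse spectral sequence degenerates, and we may assume $K$ is perverse. Its Euler characteristic is zero. By the Grothendieck–Ogg–Shafarevich formula, its composition factors are shifted Kummer sheaves. A quotient $\chi^{-1}[1]$ would give $H^1_c(K\otimes\chi)\ne0$. ∎

**Proposition 3.2.**

(a) If $M$ is flat, then $M*-$ is t-exact on $D(T\times S)$.

(b) Flat sheaves are closed under convolution, extensions, summands and cokernels of monomorphisms. A flat sheaf has no nonzero negligible quotient.

(c) Every perverse sheaf on $T$ embeds in a flat one.

*Proof.* (a) On $\mathbb G_m$, let $L_1\subset L_2\subset\cdots$ be the tame unipotent local systems given by Jordan blocks of sizes $1,2,\dots$. Use the same notation for their exterior products on $T=\mathbb G_m^r$. Consider the ind-perverse sheaves
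$$\mu^i_\chi(K)=\{{}^pH^i((\chi\otimes L_n)[r]*K)\}_n .$$

We claim that $\mu^i_\chi(K)=0$ for perverse $K$ and $i\neq0$. Treating one coordinate at a time, assume $r=1$. Only $i=1$ matters, and we may take $K$ simple. By adjunction and (P2), ${}^pH^1(\chi[1]*K)=0$ unless $K=\chi[1]\boxtimes K'$. If $K$ is not of this form, all terms of the system vanish. If it is, the terms are $K\otimes H^2_c(\mathbb G_m,L_n)$ and the transition maps vanish.

It follows that $\mu_\chi^i(K)=\mu^0_\chi({}^pH^iK)$ for every complex $K$. If all the $\mu^i_\chi(K)$ vanish, the sequences $0\to\Lambda\to L_{n+1}\to L_n\to0$ in each coordinate give $\chi*K=0$ for all $\chi$. Then $K=0$ by Lemma 3.1. Thus $K$ is perverse exactly when $\mu^i_\chi(K)=0$ for all $\chi$ and all $i\neq0$.

The composition factors of $(\chi\otimes L_n)*K$ have the form $\chi[r]\boxtimes K'$. On these, $M*-$ is tensor product with $R\Gamma_c(T,M\otimes\chi^{-1})$, which lies in degree $0$. Hence $\mu^i_\chi(M*K)=M*\mu^i_\chi(K)$, and (a) follows.

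(b) The closure properties follow from (a), the Künneth formula and long exact sequences. For a coroot $\beta^\vee$, the functor ${}^pH^1(\beta^\vee_!\Lambda[1]*-)$ is right exact. It kills flat sheaves by (a), and it does not kill a nonzero $\beta^\vee$-equivariant perverse sheaf. This gives the last assertion.

(c) We use a version of Beilinson's basic lemma [Be1] that is uniform in $\chi$. Let $j:T\to\mathbb P^r$ be the standard embedding and $N_\chi=j_!(M\otimes\chi)$. We claim there is a hyperplane $i:H\to\mathbb P^r$ such that
$$i^*N_\chi[-2]\xrightarrow{\ \sim\ } i^!N_\chi\quad\text{for all }\chi. \tag{3.1}$$
For $\overline{\mathbb F}_\ell$, we use the following results about sheaves on smooth varieties.

- Complexes with the same wild ramification have the same characteristic cycle [SY, Theorem 0.1].
- The singular support of a perverse sheaf is the support of its characteristic cycle [Sa, Proposition 5.14]. Its dimension is that of the variety [Be2].
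- The purity map is an isomorphism for a morphism transversal to the singular support [Sa, Proposition 8.13].

Since $\chi$ has order prime to $p$, the perverse sheaves $N_\chi$ have the same wild ramification, hence the same singular support. Its projectivization has dimension at most $r-1$, so it does not dominate the dual projective space. A general hyperplane is therefore transversal to it.

For $\overline{\mathbb Q}_\ell$, choose an integral model of $M$ and apply the preceding case to the perverse cohomology sheaves of its reduction. Every $\chi$ has an integral model, so (3.1) follows by Nakayama's lemma.

Let $u$ be the inclusion of $\mathbb P^r\smallsetminus H$. By (3.1), there is an exact sequence of perverse sheaves
$$0\to N_\chi\to u_*u^*N_\chi\to i_*i^*N_\chi[-1]\to0 .$$
In particular, $u_*u^*N_\chi$ has zero stalks outside $T$. Thus $M$ embeds in $M'=(u_*u^*j_!M)|_T$, and
$$R\Gamma_c(T,M'\otimes\chi)=R\Gamma(\mathbb P^r\smallsetminus H,N_\chi).$$
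By (P1), the left side lies in degrees $\geq0$ and the right side in degrees $\leq0$. ∎

## 4. Averaging functors

For $w\ne1$, the group $wVw^{-1}$ contains a simple root subgroup. By (P3), a complex that is $V$-equivariant on one side and $(U,\mathcal L)$-equivariant on the other vanishes off the open Bruhat cell. Hence $M\mapsto M*m$ is an equivalence $D(T)\to e*D(G)*e_\psi$. Moreover, $M$ is perverse exactly when $M*m[-2d]$ is. This defines $\xi$. We also put
$$\Psi(M)=\mathcal L*M*m\in\mathcal W .$$

The next lemma is from [BBM]. We recall the proof, since it works for any $\Lambda$.

**Lemma 4.1.** For a $G$-variety $X$, the functor $e[-d]*-:e_\psi*D(X)\to e*D(X)$ is left adjoint to $\mathcal L[d]*-$. The counit is induced by the restriction map $\mathcal L\to\delta$. Both functors are t-exact.

*Proof.* Let $F\in e*D(X)$. The action map $a:U\times X\to X$ is the open embedding $j:U\times X\to G\times^{B^-}X$ followed by a proper map. Pull $j_*(\mathcal L\boxtimes F)$ back to $G\times X$. On the factor $G$, the result is left $(U,\mathcal L)$-equivariant, and it is right $V$-equivariant because $V$ is normal in $B^-$. It therefore vanishes off the open cell.

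So $a_!(\mathcal L\boxtimes F)=a_*(\mathcal L\boxtimes F)$, and (P1) shows that $\mathcal L[d]*-$ is t-exact. For $A\in e_\psi*D(X)$, restriction to $1\in U$ gives
$$\operatorname{Hom}(A,\mathcal L*F)=\operatorname{Hom}(\mathcal L\boxtimes A,\mathcal L\boxtimes F)=\operatorname{Hom}(A,F)=\operatorname{Hom}(e*A,F).$$
The left adjoint is right t-exact by adjunction and left t-exact by (P1). ∎

Let $\mathcal B=G/B^-$, with base point $o$. Let $B_b$ be the stabilizer of $b\in\mathcal B$ and $V_b$ its unipotent radical. The horocycle space is $Y=\{(b,V_bg)\}$. It has commuting actions of $G$ on the left, of $G$ on the right, and of $T=B_b/V_b$. From the projections $G\xleftarrow{\operatorname{pr}}\mathcal B\times G\xrightarrow{q}Y$ we obtain an adjoint pair
$$\mathsf H=q_!\operatorname{pr}^*[d]\quad\dashv\quad\mathsf R=\operatorname{pr}_*q^*[d].$$
Both commute with right convolution, and $\mathsf H$ has perverse amplitude in $[0,d]$.

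For $K\in D(Y)$, put $K_o=(q^*K)|_{o\times G}[d]$. Thus $(\mathsf HF)_o=e*F$. Let $Y_1=\{g\in B_b\}=\mathcal B\times T$. For $N\in D(T)$, put $\widetilde N=\Lambda_{\mathcal B}[d]\boxtimes N$ on $Y_1$. Then $\mathsf H\delta=\widetilde\delta$, so $\mathsf{RH}\cong\Sigma*-$, where $\Sigma=\mathsf R\widetilde\delta$ is the Springer sheaf.

**Lemma 4.2.**

(a) The functor $N\mapsto\mathsf R\widetilde N$ is t-exact.

(b) There is an exact sequence $0\to\delta\to\Sigma\to Q\to0$ of perverse sheaves. For $F\in D^{\ge0}(G)$, the map ${}^pH^0F\to{}^pH^0(\Sigma*F)$ is injective.

(c) If $P={}^pH^nF$ is the top nonzero perverse cohomology of $F$, then $\operatorname{Hom}(\mathsf HF,\mathsf HP[-n])\neq0$. In particular, $\mathsf HF\in D^{\le0}$ implies $F\in D^{\leq0}$.

(d) If $K\in D(Y)$ is left $(U,\mathcal L)$-equivariant, then $\mathsf RK\cong\mathcal L*K_o$. Under this isomorphism, the restriction map $\mathsf RK\to K_o$ is induced by $\mathcal L\to\delta$.

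*Proof.* (a) Let $\widetilde G=q^{-1}(Y_1)$. For a subvariety $T'\subset T$, let $\widetilde G'$ be its preimage in $\widetilde G$. The part of $\widetilde G'\times_G\widetilde G'$ where the two Borel subgroups have relative position $w$ has dimension at most
$$(d+l(w))+(\dim T'+d-l(w))=\dim\widetilde G'.$$
So $\widetilde G'\to G$ is semismall, which gives right t-exactness. Verdier duality gives left t-exactness.

(b) The adjunction unit $\delta\to\Sigma$ is nonzero, hence injective. By (P1), $Q*F\in D^{\ge0}$.

(c) By (b), the composite $F\to P[-n]\to\Sigma*P[-n]$ is nonzero. Now use adjunction and $\mathsf HP\in D^{\geq0}$.

(d) By (P3), $q^*K$ vanishes off $Uo\times G$. On that open set, $q^*K[d]$ is $(uo,g)\mapsto\mathcal L(u)\otimes K_o(u^{-1}g)$. Push forward along the proper map $\operatorname{pr}$. ∎

**Corollary 4.3.** The functors $\xi\dashv\Psi$ are t-exact, and $\xi$ is conservative.

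*Proof.* Lemma 4.1 gives the first statement. For $A\in\mathcal W$, Lemma 4.2(d) gives $\Sigma*A=\mathcal L*e*A$. So $\xi A=0$ forces $A=0$ by Lemma 4.2(b). ∎

## 5. The functor $\xi\Psi$

Objects of $e*D(G)*e$ act on $D(T)\cong e*D(G)*e_\psi$ by left convolution. The functor $C=\xi\Psi$ is the action of $\Xi=e*\mathcal L*e$, and the counit comes from $\epsilon:\Xi\to e$.

For a simple reflection $s=s_\alpha$, put $\mathcal L_s=\mathcal L|_{U_\alpha}$. Let $C_s$ be the action of $\Xi_s=e*\mathcal L_s*e$, and let $\epsilon_s:\Xi_s\to e$ be induced by $\mathcal L_s\to\delta$.

For a set $I$ of simple reflections, let $G_IV^I\supset B^-$ be the corresponding parabolic subgroup, with Levi factor $G_I$. Let $e^I$ be the idempotent of $V^I$. It commutes with $D(G_I)$. In particular $e=e_{-\alpha}*e^s$, where $e_{-\alpha}$ is the idempotent of $U_{-\alpha}$.

For $A\in e_\psi*D(G)$, Lemma 4.1 for $G_s$ gives a unit map $e^s*A\to\mathcal L_s*e*A$. Convolving it with $e_{-\alpha}$ gives
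$$c_s:e*A\to\Xi_s*e*A,\qquad \epsilon_sc_s=1 .$$
The unit is the unique lift of the canonical map $e^s*A\to e*A$. Hence $c_s$ commutes with right convolution.

**Levi subgroups.** For $A\in\mathcal W$, the complex $e^I*A$ vanishes off $V^IG_IU$ by (P3). So it equals $e^I*A_I*e_\psi$ for a bi-Whittaker complex $A_I$ on $G_I$. The functor $K\mapsto e^I*K*e_\psi$ commutes with left convolution by $D(G_I)$. Therefore $\xi A=\xi A_I$, with the same maps $c_s$ for $s\in I$.

**Parameters.** The constructions of this section make sense on $G\times S$. They commute with pullback, tensor product and $!$-pushforward along $S$. Take $S=T$, and let $\Delta$ be the constant perverse sheaf on the diagonal of $T\times T$. Every $M\in D(T)$ is obtained from $\Delta$ by these operations. So the natural transformations considered below between endofunctors of $D(T)$ are determined by their values on $\Delta$.

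### Rank one

Define $a,\operatorname{pr}:T\times\mathbb G_m\to T$ by $a(t,z)=\alpha^\vee(z)t$ and $\operatorname{pr}(t,z)=t$. Put
$$E_\alpha M=\nu_\alpha^!\nu_{\alpha!}M=\operatorname{pr}_!a^*M[2].$$
The sections $z=1$ and $z=\alpha(t)^{-1}$ give Gysin maps $\gamma:M\to E_\alpha M$ and $\gamma':sM\to E_\alpha M$. They are adjoint to the identity of $\nu_{\alpha!}M$ and to the isomorphism $\nu_{\alpha!}sM\cong\nu_{\alpha!}M$, respectively. Thus an equivariant structure $\phi_s:M\to sM$ satisfies the centrality condition exactly when $\gamma=\gamma'\phi_s$.

Let $\mathcal K=x_{12}^*\mathrm{AS}[4]$ on $SL_2$, where $x_{12}$ is the upper right entry. Put $\mathcal K_s=f_{\alpha!}\mathcal K*e$.

**Lemma 5.1.** The object $\mathcal K_s$ acts on $D(T)$ as $s$. There is a map $\pi_s:\Xi_s\to\mathcal K_s$ giving functorial distinguished triangles
$$C_sM\xrightarrow{(\epsilon_s,\pi_s)}M\oplus sM\xrightarrow{(\gamma,-\gamma')}E_\alpha M\to . \tag{5.1}$$

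*Proof.* First take $G=SL_2$. The first row identifies $V\backslash SL_2$ with $\mathbb A^2\smallsetminus0$. Then $\Xi_s$ is the tensor product of $\mathcal K$ with the pullback of $\varpi_!\Lambda$, where $\varpi(x,y)=(1+xy,x)$.

The source of $\varpi$ is the blow-up of the point $(1,0)$, minus the strict transform of $\{x_{12}=0\}$. The direct image of $\Lambda$ from the blow-up is $\delta_{(1,0)}[-2]\oplus\Lambda$, the first summand being given by the class of the exceptional curve. This curve meets the strict transform transversally. We obtain a triangle
$$\Xi_s\to e\oplus\mathcal K\to\Lambda_{B^-}[4]\to,$$
whose second arrow is the Gysin map on $e$ and the restriction map on $\mathcal K$. Restricting to $B^-$ shows that $\Xi_s\to e$ is a nonzero multiple of $\epsilon_s$. Rescale so that it equals $\epsilon_s$. For general $G$, apply $f_{\alpha!}(-)*e$.

Let $K$ be a complex on $SL_2$ that is bi-equivariant under the lower unipotent subgroup. Computing convolution on the open cell shows that $f_{\alpha!}K*e$ acts by $M\mapsto\operatorname{pr}_!(a^*M\otimes\kappa)$, where
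$$\kappa(t,z)=\int_{x\in\mathbb A^1}K\begin{pmatrix}z^{-1}&x\\0&z\end{pmatrix}\otimes\mathrm{AS}\Big(\frac{-x}{z\alpha(t)}\Big)[-2].$$
Here $\int$ denotes $!$-pushforward. For $K=e$, $\mathcal K$ and $\Lambda_{B^-}[4]$, we get $\kappa=\Lambda_{z=1}$, $\Lambda_{z\alpha(t)=1}$ and $\Lambda[2]$, respectively.

The restriction map on $\mathcal K$ becomes the pullback of the Fourier transform of $\Lambda_{\mathbb A^1}\to\delta_0$ under the smooth function $1-(z\alpha(t))^{-1}$. This Fourier transform is a nonzero multiple of the Gysin map. Rescaling the identification of the action of $\mathcal K_s$ with $s$ gives (5.1). ∎

Let $J_s$ be the fibre of $\epsilon_s:C_s\to\mathrm{id}$. It is the action of the restriction of $\Xi_s$ to $B^-sB^-$. By (5.1),
$$J_sM\cong\alpha^\vee_!(j_*\Lambda[1])*sM,\qquad j:\mathbb G_m\smallsetminus\{1\}\to\mathbb G_m .$$
The triangle $j_*\Lambda[1]\to\delta\to\Lambda[2]$ shows that every Kummer twist of $j_*\Lambda[1]$ has one-dimensional $H_c^*$, in degree $0$. By Proposition 3.2, $J_s$ and $C_s$ are t-exact and preserve flatness. Since $E_\alpha M$ is negligible, modulo negligible objects we have $J_s\cong s$ and $C_s\cong\mathrm{id}\oplus s$.

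### The Bruhat filtration

For a word $\mathbf w=s_1\cdots s_n$, put $C_{\mathbf w}=C_{s_1}\cdots C_{s_n}$ and $J_{\mathbf w}=J_{s_1}\cdots J_{s_n}$. By exactness, for perverse $M$ the subobject $J_{\mathbf w}M\subset C_{\mathbf w}M$ is the common kernel of the $n$ maps that delete a letter using $\epsilon_{s_i}$. Define
$$\beta_{\mathbf w}:\Xi\to\Xi_{s_1}*\cdots*\Xi_{s_n},\qquad\beta_\emptyset=\epsilon,\quad\beta_{s\mathbf w}=(\Xi_s*\beta_{\mathbf w})\circ c_s .$$

**Lemma 5.2.** If $\mathbf w$ is a reduced word for $w$, then $\beta_{\mathbf w}$ is an isomorphism over $B^-wB^-$.

*Proof.* For $w=1$, this holds because $U\cap B^-=1$. Assume it for $w$, and let $sw>w$. Let $\Xi^w$ be the restriction of $\Xi$ to $B^-wB^-$. Put
$$O=B^-wB^-\sqcup B^-swB^-=V^sU_\alpha T\dot wV\ \sqcup\ V^sT\dot s\dot wV .$$
Restriction to $O$ commutes with left convolution by complexes on $G_sV^s$. Over $O$, the map $\beta_{\mathbf w}$ identifies with $\Xi|_O\to\Xi^w$. So $\beta_{s\mathbf w}|_O=e_{-\alpha}*h$, where
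$$h:K=(e^s*\mathcal L*e)|_O\to\mathcal L_s*\Xi^w$$
lifts the composite $K\to e_{-\alpha}*K=\Xi|_O\to\Xi^w$. It suffices to show that $h$ is an isomorphism.

Its source and target are left $(V^sU_\alpha,\mathcal L_s)$-equivariant and right $V$-equivariant. Since $w^{-1}\alpha>0$, both vanish on $V^sT\dot s\dot wV$ by (P3). It remains to check stalks on $T\dot w$.

There, $K\to e_{-\alpha}*K$ is an isomorphism because $U_{-\alpha}t\dot w\subset t\dot wV$. The map $\mathcal L_s*\Xi^w\to\Xi^w$ is also an isomorphism there, because $ut\dot w\in B^-swB^-$ for $1\ne u\in U_\alpha$. Hence so is $h$. ∎

Call a set of words *complete* if it contains a reduced word for every element of $W$.

**Corollary 5.3.** Let $M$ be perverse.

(a) Choose a reduced word $\mathbf w$ for each $w\in W$. Then $CM$ has a filtration with graded pieces $J_{\mathbf w}M$. In particular, $C$ preserves flatness and $\lambda(CM)=|W|\lambda(M)$.

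(b) As $\mathbf w$ runs over a complete set, the maps $\beta_{\mathbf w}:CM\to C_{\mathbf w}M$ are jointly injective.

*Proof.* Enumerate $W$ as $w_1,w_2,\dots$ compatibly with the Bruhat order. Let $C^{(i)}$ be the action of the restriction of $\Xi$ to the first $i$ cells. By Lemma 5.2, $\beta_{\mathbf w_i}$ factors through $C^{(i)}M$ and identifies the fibre of $C^{(i)}M\to C^{(i-1)}M$ with $J_{\mathbf w_i}M\subset C_{\mathbf w_i}M$. Both statements follow by induction on $i$. ∎

**Proposition 5.4.** The maps $\phi_s=\pi_sc_s:\xi A\to s\,\xi A$ define a central $W$-equivariant structure on $\xi A$. It is natural and monoidal in $A\in\mathcal W$.

*Proof.* By (5.1), $\gamma=\gamma'\phi_s$. For $A=e_\psi$ we have $\xi A=\delta$. The sheaf $a^*\delta$ is constant on the curve $t=\alpha^\vee(z)^{-1}$, which both sections meet transversally in the single point $z=1$. So in this case $\gamma=\gamma'\neq0$ and $\phi_s=1$. In particular, $\theta=\pi_sc_s:m\to\mathcal K_s*m$ is invertible.

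The action $g\mapsto s(t)gt^{-1}$ of $T$ on $G$ lifts to $SL_2$, where it fixes $x_{12}$. It therefore gives isomorphisms $\mathcal K_s*M\cong sM*\mathcal K_s$, multiplicative in $M\in D(T)$. Followed by $\theta^{-1}$, they identify the action of $\mathcal K_s$ with $s$. This is the identification of Lemma 5.1, because the two differ by a scalar on $\Delta$ and agree on $\delta$. Since $c_s$ commutes with right convolution, $\phi_s$ is the composite
$$\xi A*m=m*A\xrightarrow{\theta}\mathcal K_s*m*A=\mathcal K_s*\xi A*m\cong s\xi A*\mathcal K_s*m\xrightarrow{\theta^{-1}}s\xi A*m .$$
So $\phi_s$ is a monoidal isomorphism.

It remains to check the relations of $W$. A word with product $1$ gives an automorphism $\tau$ of $\xi$. By Corollary 5.3(a) with parameters, the non-negligible composition factors of $C\Delta$ are the $w\Delta$, each occurring once. So $\epsilon$ spans $\operatorname{Hom}(C\Delta,\Delta)$. Hence there is a scalar $c$ with $\epsilon\circ\tau_{\Psi M}=c\,\epsilon$ for all $M$. Naturality along the unit $A\to\Psi\xi A$ gives $\tau_A=c$. Taking $A=e_\psi$ gives $c=1$. ∎

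## 6. Proof of Theorem A

Let $\mathcal D$ be the category of perverse sheaves $X$ on $T$ equipped with maps $c_s:X\to C_sX$ such that $\epsilon_sc_s=1$ for every simple $s$. These maps play the role of Demazure operators. The category $\mathcal D$ is abelian, and $\xi$ gives an exact faithful functor $\mathcal A\to\mathcal D$.

For $X\in\mathcal D$ and a map of perverse sheaves $f:X\to N$, define $f_{\mathbf w}:X\to C_{\mathbf w}N$ by
$$f_\emptyset=f,\qquad f_{s\mathbf w}=C_s(f_{\mathbf w})\circ c_s.$$
Since each $C_s$ is exact and $X$ has finite length, $\bigcap_{\mathbf w}\ker f_{\mathbf w}$ is the largest $\mathcal D$-subobject of $X$ killed by $f$.

Suppose $X=\xi A$. Let $f^\sharp:X\to CN$ be the image under $\xi$ of the adjoint map $A\to\Psi N$. Then $f_{\mathbf w}=\beta_{\mathbf w}f^\sharp$. By Corollary 5.3(b), for every complete set $\Omega$,
$$\bigcap_{\mathbf w\in\Omega}\ker f_{\mathbf w}=\ker f^\sharp=\xi\big(\ker(A\to\Psi N)\big). \tag{6.1}$$

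**Lemma 6.1.** The functor $\mathcal A\to\mathcal D$ is fully faithful, and its essential image is closed under subobjects.

*Proof.* For a $\mathcal D$-subobject $X'\subset\xi A$, apply (6.1) to $f:\xi A\to\xi A/X'$. This shows that $X'$ comes from a subobject of $A$. In particular, the graph of a $\mathcal D$-morphism $\xi A\to\xi A'$ comes from a subobject of $A\oplus A'$. That subobject projects isomorphically to $A$, since $\xi$ is conservative. ∎

We will use the following construction twice. For $M\in\mathcal D$, put
$$X=M\oplus CM,\qquad f=(1,\epsilon):X\to M,\qquad\overline X=X\Big/\bigcap_{\mathbf w}\ker f_{\mathbf w}. \tag{6.2}$$
Both $M$ and $CM$ inject into $\overline X$, the latter by Corollary 5.3(b). If $CM=\overline X$, then $M$ comes from $\mathcal A$ by Lemma 6.1.

Let $\mathcal A^{\rm fl}\subset\mathcal A$ consist of the $A$ with $\xi A$ flat. By Proposition 3.2(b) and Corollary 4.3, it is a monoidal subcategory of $\mathcal W$.

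**Proposition 6.2.** The functor $(\xi,\phi):\mathcal A^{\rm fl}\to\mathcal E$ is an equivalence, compatible with convolution.

*Proof.* Let $g:\xi A\to\xi A'$ be $W$-equivariant, with $\xi A$ flat. The map $c_sg-C_s(g)c_s$ lands in $\ker(\epsilon_s,\pi_s)$, which is negligible. It vanishes by Proposition 3.2(b). Lemma 6.1 now gives full faithfulness.

Let $M\in\mathcal E$. By centrality and (5.1), $(1,\phi_s)$ lifts to a map $c_s:M\to C_sM$. So $M\in\mathcal D$, and we can form (6.2). The object $X$ is $W$-equivariant.

Modulo negligible objects, $C_{\mathbf w}M$ is the sum of the $vM$ over the subwords of $\mathbf w$, where $v\in W$ is the product of the subword. The corresponding component of $f_{\mathbf w}$ is $v(f)\phi_v$, which depends only on $v$. Hence
$$\lambda(\overline X)\le|W|\lambda(M)=\lambda(CM).$$
So $\overline X/CM$ is negligible. It is a quotient of the flat sheaf $M$, hence zero. Thus $M$ comes from $\mathcal A$. Compatibility with convolution is Proposition 5.4. ∎

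*Proof of Theorem A.* If $\xi A\to N$ is a monomorphism, so is its adjoint $A\to\Psi N$. By Proposition 3.2(c) and Corollary 5.3(a), every $A\in\mathcal A$ therefore embeds in an object of $\mathcal A^{\rm fl}$. Perverse sheaves on $T$ have $H^i_c=0$ for $i>r$, so after $r$ such embeddings the cokernel lies in $\mathcal A^{\rm fl}$. Together with Proposition 3.2(b), this gives $D^b(\mathcal E)\simeq D^b(\mathcal A)$.

The $\infty$-category $K^b(\mathcal E)$ of bounded complexes is the stable envelope of the additive category $\mathcal E$. So the monoidal inclusion $\mathcal E\simeq\mathcal A^{\rm fl}\subset\mathcal W$ extends to an exact monoidal functor $K^b(\mathcal E)\to\mathcal W$. It kills the acyclic complexes, which form a tensor ideal by Proposition 3.2(a). We obtain a monoidal functor
$$D^b(\mathcal A)\simeq D^b(\mathcal E)\to\mathcal W$$
that is t-exact and is the identity on hearts.

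Such a functor is an equivalence if every $x\in\operatorname{Hom}_{\mathcal W}(A,A'[i])$, with $A,A'\in\mathcal A$ and $i>0$, is killed by a monomorphism out of $A'$ [Be1, Lemma 1.4]. Beilinson's theorem $D^b(\operatorname{Perv}T)\simeq D(T)$ for field coefficients [Be1, Theorem 1.3] gives a monomorphism $\xi A'\to N$ killing $\xi x$. Its adjoint $A'\to\Psi N$ kills $x$.

Finally, $\mathcal E$ is symmetric monoidal because $T$ is commutative. Hence so is $D^b(\mathcal E)$. ∎

## 7. Proof of Theorem B

**Lemma 7.1.** Suppose $2\neq0$ in $\Lambda$. Then $M$ is central if and only if $s_\alpha$ acts trivially on $H^*_c(T,M\otimes\chi)$ for every root $\alpha$ and every $\chi$ with $\alpha^{\vee*}\chi$ trivial.

*Proof.* By conjugation, we may restrict to simple $\alpha$. Let $K$ be the $(-1)$-eigensummand of $\nu_{\alpha!}M$. Each $\chi$ as in the statement descends to some $\bar\chi$ on $[T/\mathbb G_m]$. The $(-1)$-eigenspace in $H_c^*(M\otimes\chi)$ is $H^*_c(K\otimes\bar\chi)$. These groups vanish if $K=0$.

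Conversely, suppose they vanish. For any $\chi$, the complex $\nu_{\alpha!}\chi$ is zero or an extension of shifts of $\bar\chi$. So $H^*_c(T,\nu_\alpha^*K\otimes\chi)=0$ for all $\chi$, and $K=0$ by Lemma 3.1. ∎

In this case, central complexes are therefore closed under cones and, by the Künneth formula, under convolution.

*Proof of B(1).* The graded endomorphism algebra of the unit is $\Lambda$ in $\mathcal W$, and $H^*(W,\Lambda)$ in $D_W(T)$. These differ when $|W|=0$ in $\Lambda$. This proves the second assertion.

Now let $|W|$ be invertible, and assume $W\neq1$. Then $D_W(T)$ is the category of $W$-equivariant objects of $D(T)$. For $N\in D_W(T)$, the group $W$ acts on $\operatorname{Hom}(\xi A,N)$ naturally in $A$, hence on $\Psi N$. The invariant summand $\Psi^WN$ defines a right adjoint to $(\xi,\phi)$.

The functor $\Psi^W$ takes flat sheaves into $\mathcal A^{\rm fl}$. By Proposition 6.2 and Yoneda's lemma, $A\to\Psi^W\xi A$ is an isomorphism for $A\in\mathcal A^{\rm fl}$. These objects generate $\mathcal W$, so $(\xi,\phi)$ is fully faithful.

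For essential surjectivity, embed $G$ in $G'=(G\times T)/Z(G)$, whose centre is a torus. Extension by zero preserves centrality and commutes with $(\xi,\phi)$. By conservativity, a bi-Whittaker complex on $G'$ is supported on $G$ if its image under $\xi$ is supported on $T$. So we may assume that the centre of $G$ is a torus. The dual group then has simply connected derived group. By Steinberg's connectedness theorem [St], the stabilizer $W_\chi$ of each Kummer sheaf is generated by the $s_\alpha$ with $\alpha^{\vee*}\chi$ trivial.

Taking the cone of the counit, it suffices to show that a central $N$ with $\Psi^WN=0$ is zero. Fix $\chi$ and put $A=\Psi(\chi^{-1}[r])$. By Corollary 5.3(a), $\xi A$ is an iterated extension of the $w\chi^{-1}[r]$. In particular, $H_c^*(\xi A\otimes\chi)\ne0$. The complex $N'=N*\xi A$ is central and has tame lisse cohomology sheaves.

The isomorphism $\Psi N*A=\mathcal L*N*m*A\cong\Psi N'$ is compatible with the counits. It is therefore $W$-equivariant, because $\phi$ is monoidal. So $\Psi^WN'=0$. By adjunction, $\operatorname{Hom}^*(\delta,N')^W=0$. By purity, the stalk of $N'$ at $1$ has no $W$-invariants.

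Suppose $N'\neq0$. Let $F$ be the stalk at $1$ of its top cohomology sheaf, and let $F_\eta\neq0$ be a generalized eigenspace of monodromy. The top group $H^*_c(T,N'\otimes\eta^{-1})$ is a nonzero quotient of $F_\eta$. The group $W_\eta$ acts trivially on it by Lemma 7.1. Hence $F_\eta^{W_\eta}\ne0$, and so $F^W\neq0$, a contradiction.

Thus $N'=0$, and the Künneth formula gives $H^*_c(N\otimes\chi)=0$. As $\chi$ was arbitrary, $N=0$ by Lemma 3.1. ∎

*Proof of B(2).* We reduce to rank two, in the spirit of [Lo]. Part (1) applies to each $G_I$ with $|I|\le2$. The case $|I|=1$ equips every central perverse sheaf $M$ with functorial maps $c_s$. For $M=\xi A$, these are the maps already defined. Lemma 6.1 gives full faithfulness.

For essential surjectivity, let $M$ be central and form (6.2). For $|I|\leq2$, the object $(X,(c_s)_{s\in I})$ comes from $G_I$. Put
$$X_n=\bigcap_{|\mathbf w|<n}\ker f_{\mathbf w},\qquad K_{\mathbf w}=X_n\cap\ker f_{\mathbf w}\quad(|\mathbf w|=n).$$
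Deleting a letter carries $f_{\mathbf w}$ to the map attached to the shorter word. Therefore $f_{\mathbf w}(X_n)\subset J_{\mathbf w}M$.

Write $\mathbf w=\mathbf{abc}$, where $\mathbf b$ is a word in $I$ and $|I|\le2$. Apply (6.1) for $G_I$ to the map $f_{\mathbf c}$, and use exactness of $C_{\mathbf a}$. It follows that $\bigcap_{\mathbf v\in\Omega}\ker f_{\mathbf{avc}}$ is the same for all sets $\Omega$ of words in $I$ that are complete for $W_I$. This has two consequences.

- If $\mathbf b=ss$, then $K_{\mathbf w}=X_n$. To see this, compare $\Omega=\{\emptyset,s\}$ with $\{\emptyset,s,ss\}$.
- If $\mathbf b$ is a reduced word for the longest element of $W_I$, then $K_{\mathbf w}$ does not depend on which reduced word is used. To see this, take $\Omega$ to consist of $\mathbf b$ and all shorter words.

By Tits' solution of the word problem, $K_{\mathbf w}=X_n$ for nonreduced $\mathbf w$, and for reduced $\mathbf w$ it depends only on the product $w$. So $X_n/X_{n+1}$ embeds in $\bigoplus_{l(w)=n}J_{\mathbf w}M$. By Corollary 5.3(a), the length of $\overline X$ is at most that of $CM$. Hence $\overline X=CM$, and $M$ comes from $\mathcal A$.

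Finally, let $G=SL_2$ and $\Lambda=\overline{\mathbb F}_2$. Here $[T/\mathbb G_m]$ is a point. For $\emptyset\ne F\subset\{\pm1\}$, let $M_F$ be the $*$-extension of $\Lambda[1]$ from $T\smallsetminus F$. It is flat and $W$-equivariant.

For $x=\pm1$, both $M_{\{x\}}$ and $\delta_x$ have one-dimensional $H_c^*$, so they are central. By Proposition 6.2, the kernel $\Lambda[1]$ of $M_{\{x\}}\to\delta_x$ comes from an object $A_x\in\mathcal A$. If $(\xi,\phi)$ were full, then $A_1\cong A_{-1}$. The pushout $M_{\{\pm1\}}$ would then come from $\mathcal A$, and so would be central.

But $W$ acts freely on $T\smallsetminus\{\pm1\}$. So $R\Gamma_c(M_{\{\pm1\}})$ is a perfect complex of $\Lambda[W]$-modules. It is nonzero and concentrated in degree $0$, hence a nonzero free module. The action of $W$ on it is not trivial. ∎

## 8. Proof of Theorem C

Let $\mathcal C(G)\subset D(G)$ and $\mathcal C(Y)\subset D(Y)$ be the thick subcategories generated by the conjugation-equivariant perverse sheaves. They are preserved by $\mathsf H$ and $\mathsf R$. The functor $\operatorname{Wh}=-*e_\psi$ maps $\mathcal C(G)$ to $\mathcal W$ and is left t-exact by (P1).

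For $K\in\mathcal C(Y)$, the complex $K_o$ is $V$-equivariant on both sides. Define $\mathbb VK\in D(T)$ by $\mathbb VK*m=K_o*e_\psi$. The functor $K\mapsto K_o[-d]$ is t-exact on $\mathcal C(Y)$, since $G$ acts transitively on $\mathcal B$. So $\mathbb V$ is t-exact by the right-handed form of Lemma 4.1. We have
$$\mathbb V\widetilde N=N,\qquad\mathbb V\mathsf H=\xi\operatorname{Wh},\qquad\operatorname{Wh}\mathsf R\cong\Psi\mathbb V. \tag{8.1}$$
The last isomorphism is Lemma 4.2(d) applied to $K*e_\psi$. That lemma also shows that it matches the counits. Thus, if $g:F\to\mathsf RK$ is adjoint to $g':\mathsf HF\to K$, then $\operatorname{Wh}(g)$ is adjoint to $\mathbb V(g')$.

**Lemma 8.1.** Let $M$ be perverse on $T$, and let $K\in\mathcal C(Y)\cap D^{\ge0}$. Then
$$\mathbb V:\operatorname{Hom}(\widetilde M,K)\to\operatorname{Hom}(M,\mathbb VK)$$
is injective. It is bijective if $K=\mathsf{HR}\widetilde N$ with $N$ perverse.

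*Proof.* By (P2), the image of a nonzero map $\widetilde M\to{}^pH^0K$ has the form $\widetilde{M'}$ with $M'\neq0$. Since $\mathbb V$ is t-exact, this gives injectivity.

Let $K=\mathsf{HR}\widetilde N$. Both sides are left exact in $N$, so by Proposition 3.2(c) we may assume $N$ is flat.

We claim that $K_o=e*\mathsf R\widetilde N$ is negligible off $B^-$, for the left translation action of $T$. Stratifying $\mathcal B$ by $V$-orbits exhibits $K_o$ as an iterated extension of shifts of the complexes
$$wN*P_w,\qquad P_w=e*\delta_{\dot w}*e*\delta_{\dot w^{-1}}*e .$$
If $sw>w$, then $P_{sw}=e*\delta_{\dot s}*P_w*\delta_{\dot s^{-1}}*e$. This operation preserves negligible complexes, and it sends $N'*e$ to $sN'*P_s$ for $N'\in D(T)$. By induction, it is enough to treat $P_s$. Off $B^-$, this complex is a shift of $f_{\alpha!}\Lambda_{\{x_{12}\ne0\}}*e$, which is $\alpha^\vee$-equivariant. The claim follows.

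Let $j:Y\smallsetminus Y_1\to Y$ be the inclusion. By equivariance, $j_*j^*$ commutes with passage from $K$ to $K_o$. So the claim shows that $\mathbb V(j_*j^*K)$ is negligible. The kernel of ${}^pH^0K\to{}^pH^0j_*j^*K$ is equivariant and supported on $Y_1$. It therefore has the form $\widetilde{N'}$.

By (8.1), $N'$ is a subobject of $\mathbb VK=CN$ with negligible quotient. But $CN$ is flat, so $N'=CN$. Hence every map $M\to\mathbb VK$ comes from a map $\widetilde M\to\widetilde{N'}\to K$. ∎

**Lemma 8.2.** A vanishing complex $Z$ lies in $D^{\le0}$, respectively $D^{\ge0}$, if and only if $\operatorname{res}(Z)$ does.

*Proof.* The perverse cohomology sheaves of $\mathsf HZ$ are the $\widetilde{N_i}$, where $N_i={}^pH^i\operatorname{res}(Z)$. So we may replace $\operatorname{res}(Z)$ by $\mathsf HZ$.

If $Z\in D^{\leq0}$, then $\operatorname{Hom}(\mathsf HZ,\widetilde{N_i}[-i])=0$ for $i>0$ by Lemma 4.2(a), so $\mathsf HZ\in D^{\leq0}$. The converse is Lemma 4.2(c).

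The functor $\mathsf H$ is left t-exact. Conversely, if $\mathsf HZ\in D^{\geq0}$, then $\Sigma*Z\in D^{\geq0}$ by Lemma 4.2(a), and $Z\in D^{\geq0}$ by Lemma 4.2(b). ∎

The next proof replaces the splitting of $\delta\to\Sigma$ by a nilpotence argument, as in the descent theory of [Ma].

**Proposition 8.3.** Every $A\in\mathcal A$ is isomorphic to $\operatorname{Wh}(Z)$ for a vanishing perverse sheaf $Z$.

*Proof.* Put $M=\xi A$ and $F=\mathsf R\widetilde M$. Then $F$ is perverse and $\operatorname{Wh}F=\Psi M$. Let $\eta:A\to\Psi M$ be the unit. By Lemma 8.1, $\xi(\eta)$ lifts to a map $\tilde c:\widetilde M\to\mathsf HF$, and $\tilde c$ is split by the counit. Write $\mathsf HF=\widetilde M\oplus K_0$ accordingly.

We construct a tower $\cdots\to F_1\to F_0=F$ in $\mathcal C(G)$ such that
$$\mathsf HF_n=\widetilde M\oplus K_n[-n],\qquad K_n\text{ is a summand of }\mathsf H(\Sigma^{*n}*F),$$
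compatibly with the inclusions of $\widetilde M$. Note that $K_n$, $\mathsf RK_n$ and $\mathsf{HR}K_n$ then lie in $D^{\ge0}$ by (P1).

Given $F_n$, let $g_n:F_n\to\mathsf RK_n[-n]$ be adjoint to the projection, and let $F_{n+1}$ be its fibre. The map $\mathsf H(g_n)$ vanishes on $\widetilde M$. For $n\geq1$, this holds for degree reasons. For $n=0$, the map $\operatorname{Wh}(g_0)\circ\eta$ is adjoint to the zero composite $M\to\mathbb V\mathsf HF\to\mathbb VK_0$. So $\mathbb V(\mathsf H(g_0)\tilde c)=0$, and Lemma 8.1 applies.

On $K_n[-n]$, the map $\mathsf H(g_n)$ is split by the counit. Take $K_{n+1}$ to be a complement of $K_n$ in $\mathsf{HR}K_n$. This completes the induction.

The map $Q[-1]\to\delta$ has cone $\Sigma$. Fix $k>\dim G$. The $k$-th convolution power $Q^{*k}[-k]\to\delta$ is zero: its source lies in $D^{\ge k}$, so its stalk at $1$ lies in positive degrees. Thus $\delta$ is a summand of an iterated extension of the objects $Q^{*i}[-i]*\Sigma$ with $0\le i<k$.

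Now $\Sigma*F_n=F\oplus\mathsf RK_n[-n]$. So $F_n$ is a summand of an iterated extension of the fixed objects $Q^{*i}[-i]*F$ and of objects of $D^{\geq n}$. Hence there is a $b$, independent of $n$, such that the perverse cohomology of $F_n$ lies in degrees $[0,b]\cup[n,\infty)$.

Take $n>b+d$ and $Z={}^p\tau^{\le b}F_n$. Since $\mathsf H$ has amplitude in $[0,d]$,
$$\mathsf HZ={}^p\tau^{<n}\mathsf HF_n=\widetilde M .$$
By Lemma 4.2(c), $Z$ is perverse. By Lemma 4.2(b), it embeds in $\Sigma*Z=\mathsf R\widetilde M$, so it is equivariant by (P2). It is vanishing, since $e*Z=M*e$.

Finally, $\xi$ sends the map $\operatorname{Wh}Z\to\operatorname{Wh}F=\Psi M$ to $\xi(\eta)$. Since $\xi$ is t-exact and conservative, this map identifies $\operatorname{Wh}Z$ with $A\subset\Psi M$. ∎

*Proof of Theorem C.* Let $Z$ be a vanishing perverse sheaf. By Lemma 8.2, $\mathsf HZ=\widetilde M$ with $M$ perverse. For $F\in\mathcal C(G)\cap D^{\ge0}$, consider
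$$\operatorname{Hom}(Z,F)\to\operatorname{Hom}(\operatorname{Wh}Z,\operatorname{Wh}F). \tag{8.2}$$
If $F$ is equivariant, the left side is also the equivariant Hom, by (P2).

The map (8.2) is injective. Indeed, $\operatorname{Wh}(g)=0$ gives $\mathsf H(g)=0$ by Lemma 8.1. Then $\Sigma*g=0$, and $g=0$ by Lemma 4.2(b).

Let $Z'\in D^{\geq0}$ be vanishing. For $F=\Sigma*Z'=\mathsf{RH}Z'$, the map (8.2) is bijective, because (8.1) identifies both sides with $\operatorname{Hom}(M,{}^pH^0\operatorname{res}Z')$. The triangle $Z'\to\Sigma*Z'\to Q*Z'$ gives left exact sequences on both sides of (8.2). A diagram chase shows that (8.2) is bijective for $F=Z'$. With Proposition 8.3, this shows that $\operatorname{Wh}$ is an equivalence from vanishing perverse sheaves to $\mathcal A$.

For such a $Z'$, choose $Z$ with $\operatorname{Wh}Z=H^0\operatorname{Wh}Z'$, and lift the canonical map to $Z\to Z'$. The cone lies in $D^{\ge1}$ by Lemma 8.2. So ${}^pH^0Z'=Z$ is vanishing. By induction, $D^\circ_G(G)$ is stable under truncation.

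Finally, $\operatorname{Wh}$ is a monoidal equivalence from the vanishing complexes with flat restriction onto $\mathcal A^{\rm fl}$. As in the proof of Theorem A, its inverse extends to a t-exact monoidal functor $\mathcal W\simeq D^b(\mathcal E)\to D^\circ_G(G)$. This is a section of $\operatorname{Wh}$. ∎

## 9. Proof of Theorem D

Let $M=\operatorname{res}(Z)$, so that $\mathsf HZ=\widetilde M=M*\mathsf H\delta$. Then
$$\mathsf H(Z*F)=M*\mathsf HF,\qquad Z*\mathsf R\widetilde N\cong\mathsf R\widetilde N*Z=\mathsf R(\widetilde{N*M}).$$
Suppose $Z*-$ is t-exact. The functor $N\mapsto\mathsf R\widetilde N$ is t-exact, and it is conservative by (8.1) and Corollary 5.3(a). So $\chi[r]*M$ is perverse for every $\chi$, which means that $M$ is flat.

Conversely, let $M$ be flat. Write $M^\dagger$ for the right adjoint of $M*-$ on any $T$-variety. By Proposition 3.2(a), it is left t-exact on $D(T\times G)$.

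Let $\operatorname{act}:T\times Y\to Y$ be the action map. Let $\mathbf R:D(Y)\to D(T\times G)$ be $\operatorname{act}^*$ followed by $\mathsf R$ with parameter $T$. It has three properties.

1. *If $\mathbf RK\in D^{\ge r}$, then $\mathsf RK\in D^{\ge0}$.* Indeed, $\mathsf RK$ is the restriction of $\mathbf RK$ to $1\times G$, which is cut out by $r$ equations.

2. *If $P$ is perverse, then $\mathbf R\mathsf HP\in D^{\ge r}$.* The complex $\mathbf R\mathsf H\delta[r]$ is the direct image of the constant perverse sheaf under a proper map $\widetilde G\to T\times G$ lifting $\widetilde G\to G$. This map is semismall by the proof of Lemma 4.2(a), so the complex is perverse. Now use $\mathbf R\mathsf HP=\mathbf R\mathsf H\delta*P$ and (P1).

3. *$\mathbf R$ commutes with $M^\dagger$.* Up to shift, the left adjoint of $\mathbf R$ is $\operatorname{act}_!(1\times q)_!(1\times\operatorname{pr})^*$, which commutes with $M*-$.

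Together these give $\mathsf RM^\dagger\mathsf HP\in D^{\ge0}$ for every perverse $P$. So for perverse $F$ and $P$, and $n>0$,
$$\operatorname{Hom}(\mathsf H(Z*F),\mathsf HP[-n])=\operatorname{Hom}(F,\mathsf RM^\dagger\mathsf HP[-n])=0 .$$
By Lemma 4.2(c), $Z*F\in D^{\le0}$. By (P1), $Z*F\in D^{\geq0}$.

Finally, let $\Lambda=\overline{\mathbb Q}_\ell$. Let $\Phi$ be a $\gamma$-sheaf of [BK], attached to a representation of the dual group with nonzero weights $\lambda_i:\mathbb G_m\to T$. By [BK], [Ch] and [LL] (see [BD, §§2.4–2.5]), $\Phi$ is a vanishing perverse sheaf, and $\operatorname{res}\Phi$ is the convolution of the sheaves $\lambda_{i!}\mathrm{AS}[1]$. Each of these is flat, since $H^*_c(\mathbb G_m,\mathrm{AS}\otimes\chi)$ is concentrated in degree $1$. By Proposition 3.2(b), $\operatorname{res}\Phi$ is flat. Hence $\Phi*-$ is t-exact. ∎

## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

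[BBM] R. Bezrukavnikov, A. Braverman, I. Mirković, *Some results about geometric Whittaker model*, Adv. Math. 186 (2004).

[BD] R. Bezrukavnikov, T. Deshpande, *Vanishing sheaves and the geometric Whittaker model*, arXiv:2310.14834.

[Be1] A. Beilinson, *On the derived category of perverse sheaves*, Lecture Notes in Math. 1289 (1987).

[Be2] A. Beilinson, *Constructible sheaves are holonomic*, Selecta Math. 22 (2016).

[BG] D. Ben-Zvi, S. Gunningham, *Symmetries of categorical representations and the quantum Ngô action*, arXiv:1712.01963.

[BITV] R. Bezrukavnikov, A. Ionov, K. Tolmachov, Y. Varshavsky, *Equivariant derived category of a reductive group as a categorical center*, arXiv:2305.02980.

[BK] A. Braverman, D. Kazhdan, *γ-sheaves on reductive groups*, Progr. Math. 210 (2003).

[BR] R. Bezrukavnikov, S. Riche, *A topological approach to Soergel theory*, arXiv:1807.07614.

[Ch] T.-H. Chen, *On the conjectures of Braverman–Kazhdan*, arXiv:1909.05467.

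[Ga] T. Gannon, *Classification of nondegenerate G-categories*; and *The universal category O and the Gelfand–Graev action*, arXiv:2309.12816.

[GG] T. Gannon, V. Ginzburg, *Quantization of the universal centralizer and central D-modules*, arXiv:2409.18054.

[Gi] V. Ginzburg, *Nil Hecke algebras and Whittaker D-modules*, arXiv:1706.06751.

[GL] O. Gabber, F. Loeser, *Faisceaux pervers ℓ-adiques sur un tore*, Duke Math. J. 83 (1996).

[KL] D. Kazhdan, G. Laumon, *Gluing of perverse sheaves and discrete series representation*, J. Geom. Phys. 5 (1988).

[LL] G. Laumon, E. Letellier, *Note on a conjecture of Braverman–Kazhdan*, Adv. Math. 419 (2023).

[Lo] G. Lonergan, *A Fourier transform for the quantum Toda lattice*, Selecta Math. 24 (2018); and *A remark on descent for Coxeter groups*, preprint (2017).

[Ma] A. Mathew, *The Galois group of a stable homotopy theory*, Adv. Math. 291 (2016).

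[RD] A. Roy Choudhury, T. Deshpande, *A construction of the symmetric monoidal structure of the geometric Whittaker model*, arXiv:2412.05092.

[Sa] T. Saito, *The characteristic cycle and the singular support of a constructible sheaf*, Invent. Math. 207 (2017).

[St] R. Steinberg, *Torsion in reductive groups*, Adv. Math. 15 (1975).

[SY] T. Saito, Y. Yatagawa, *Wild ramification determines the characteristic cycle*, Ann. Sci. Éc. Norm. Supér. 50 (2017).
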